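# The sharp Cwikel–Lieb–Rozenblum inequality in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Schrödinger operator $-\Delta-V$ on $\mathbb R^3$ has at most $\frac{4}{3\sqrt3\,\pi^2}\int V_+^{3/2}$ negative eigenvalues, and on $\mathbb R^4$ at most $\frac{3}{32\pi^2}\int V_+^2$. Both constants are optimal. This proves the Lieb–Thirring conjecture for the number of bound states in these dimensions. We also find the optimal constant, $1/\pi$, for the relativistic operator $\sqrt{-\Delta}-V$ in the plane. All three bounds hold for matrix potentials and for arbitrary magnetic or non-abelian gauge fields. As consequences, we improve the known constant in every dimension $d\ge5$ and determine all higher Yamabe invariants of $\mathbb S^3$ and $\mathbb S^4$.

## 1. Introduction

The Cwikel–Lieb–Rozenblum (CLR) inequality [Cw, Li, Ro] bounds the number of negative eigenvalues of a Schrödinger operator:
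$$
N_-(-\Delta-V)\le L_{0,d}\int_{\mathbb R^d}V_+^{d/2}\,dx,\qquad d\ge3 .
$$
It is the model for bounds on the number of bound states by a phase-space volume, such as those of Vugalter and Weidl [VW] for pseudo-relativistic pair operators. The basic question is by how much the number of bound states can exceed that volume. In other words, one wants to know the optimal constant $L_{0,d}$ and to compare it with the case $\gamma=0$ of the semiclassical constant
$$
L^{\rm cl}_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)} .
$$

### Previous results

Potentials with one bound state give $L_{0,d}\ge S_d^{-d/2}$, where $S_d$ is the sharp Sobolev constant. The conjecture that equality holds in low dimensions goes back to Glaser, Martin, Grosse and Thirring [GMGT] and to Lieb and Thirring [LT] in 1976. Glaser, Grosse and Martin [GGM] proved the conjectured bound for radial potentials when $d=4$, and showed that it fails when $d\ge7$. The value of $L_{0,d}$ was not known in any dimension; see [Fr, FGL, HPP].

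The best upper bounds were the following.

- For $d=3,4$ they were Lieb's bounds [Li] of 1976, $L_{0,3}\le0.1156$ and $L_{0,4}\le 6.04\,L^{\rm cl}_{0,4}$. The first was extended to non-abelian gauge fields in [RSS].
- For $d\ge5$ they are due to Carvalho Corso and Ried [CR, Co], who optimized the method of Hundertmark, Kunstmann, Ried and Vugalter [HKRV]. These bounds exceed $5.34\,L^{\rm cl}_{0,d}$.
- For $\sqrt{-\Delta}-V$ on $\mathbb R^2$, the same method gives $N_-\le\frac12\int V_+^2$ [Co].

The one-dimensional Lieb–Thirring conjecture, which concerns eigenvalue moments, was recently proved by Read and Schulz [RS] for $\gamma=1$ and in [OA] for $\frac12<\gamma<\frac32$.

### Results

Fix $q\ge1$. Let $A_1,\dots,A_d$ be Hermitian $q\times q$ matrix functions with entries in $L^2_{\rm loc}(\mathbb R^d)$, and put $D_j=\partial_j+iA_j$. Let $H_A$ be the operator defined by closing the form $\sum_j\|D_ju\|^2$ on $C_c^\infty(\mathbb R^d;\mathbb C^q)$. Thus $H_0=-\Delta$.

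Let $V$ be a measurable function with values in the nonnegative $q\times q$ matrices. For an operator $K\ge0$, let $N_-(K-V)$ be the supremum of the dimensions of subspaces of its form domain on which
$$
\|K^{1/2}u\|^2<\int\langle u,Vu\rangle\,dx\qquad(u\ne0).
$$
By the variational principle, this is the total multiplicity of the negative spectrum of $K-V$. Potentials of either sign are covered by replacing $V$ with $V_+$.

**Theorem 1.** *For all $q$, $A$ and $V$ as above,*
$$
N_-(H_A-V)\le\frac{4}{3\sqrt3\,\pi^2}\int_{\mathbb R^3}\operatorname{tr}V^{3/2}\,dx\qquad(d=3),\tag{1}
$$
$$
N_-(H_A-V)\le\frac{3}{32\pi^2}\int_{\mathbb R^4}\operatorname{tr}V^{2}\,dx\qquad(d=4),\tag{2}
$$
$$
N_-\big(\sqrt{H_A}-V\big)\le\frac1\pi\int_{\mathbb R^2}\operatorname{tr}V^{2}\,dx\qquad(d=2).\tag{3}
$$
*All three constants are optimal, already for $q=1$ and $A=0$.*

In particular,
$$
L_{0,3}=S_3^{-3/2}=\tfrac{8}{\sqrt3}L^{\rm cl}_{0,3}\approx0.0780,\qquad L_{0,4}=S_4^{-2}=3L^{\rm cl}_{0,4}.
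$$

**Corollary 2.** *For every $d\ge4$ one has $L_{0,d}\le3L^{\rm cl}_{0,d}$.*

For a metric $h$ conformal to the round metric on $\mathbb S^d$, let $\lambda_1(h)\le\lambda_2(h)\le\cdots$ be the eigenvalues of the conformal Laplacian $P_h=-\Delta_h+\frac{d-2}{4(d-1)}\mathrm{Scal}_h$. The higher Yamabe invariants of Ammann and Humbert [AH] are
$$
\Lambda_k(\mathbb S^d)=\inf_h\lambda_k(h)\operatorname{Vol}(h)^{2/d}.
$$
Their values were known for $k=1,2$. For general $k$ one had $\Lambda_k\ge e^{-1}k^{2/d}S_d$ [HPP], together with the bounds implied by the CLR constants listed above.

**Corollary 3.** *For $d=3,4$ and every $k\ge1$, $\Lambda_k(\mathbb S^d)=k^{2/d}S_d$.*

We do not determine $L_{0,d}$ for $d\ge5$, nor the optimal relativistic constant for $d\ge3$.

### Method

If $u>0$ solves $-\Delta u=Wu$, then $\Phi=\log u$ solves $-\Delta\Phi-|\nabla\Phi|^2=W$. We attach to an $N$-dimensional space of trial functions a solution $\Phi$ of the same equation with values in the Hermitian $N\times N$ matrices. At infinity, $\Phi$ behaves like the logarithm of the Green function times the identity matrix, so its fluxes at infinity are proportional to $N$.

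In dimensions at most four, $\operatorname{tr}(\nabla\Phi)^2$ is subharmonic away from the source. This gives a sharp bound for the flux, and it also gives the compactness needed to construct $\Phi$. To prove (1), we regard $\mathbb R^3$ as the boundary of a four-dimensional half-space.

Several ideas come from earlier work. Completing a square with a matrix function built from all the trial functions is a key step in [RS], and matrix Riccati equations appear in [BL]. We take from [OA], where it is applied to ordinary differential equations, the device of mixing the trial functions by a triangular matrix and counting solutions modulo signs. For $N=1$, the inequalities of Section 2 are familiar from the Cheng–Yau gradient estimate, Obata's identity and the four-dimensional Gauss–Bonnet formula. The new ingredients are the matrix elliptic problem, its solvability, and its sharp flux inequalities.

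## 2. Pointwise inequalities

Let $\mathcal H_N$ be the space of Hermitian $N\times N$ matrices. For any matrix $M$, put $|M|^2=\operatorname{tr}M^*M$.

Let $\Phi$ be a smooth $\mathcal H_N$-valued function on an open subset of $\mathbb R^n$ or of the unit sphere $\mathbb S^n$. In an orthonormal frame, define
$$
B_a=\nabla_a\Phi,\qquad X_{ab}=\nabla_a\nabla_b\Phi,\qquad S_{ab}=\tfrac12(B_aB_b+B_bB_a),
$$
$$
T=(\nabla\Phi)^2:=\sum_aB_a^2,\qquad e=\operatorname{tr}T=|\nabla\Phi|^2,\qquad W=-\Delta\Phi-T .
$$
Note that $(\nabla\Phi)^2$ is a nonnegative matrix, while $e$ is a scalar. For arrays of Hermitian matrices, write $\langle X,S\rangle=\sum_{a,b}\operatorname{tr}X_{ab}S_{ab}$ and $|X|^2=\langle X,X\rangle$.

Since $S_{ab}$ is the Hermitian part of $B_aB_b$,
$$
|S|^2\le\sum_{a,b}|B_aB_b|^2=\sum_{a,b}\operatorname{tr}B_a^2B_b^2=\operatorname{tr}T^2. \tag{4}
$$
For real $k$ we have $\sum_a(X_{aa}-kS_{aa})=-W-(k+1)T$. The Cauchy–Schwarz inequality therefore gives
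$$
|X-kS|^2\ge\tfrac1n\operatorname{tr}\big(W+(k+1)T\big)^2. \tag{5}
$$
By the product rule and cyclicity of the trace,
$$
\sum_a\operatorname{tr}(B_a\nabla_aT)=2\langle X,S\rangle. \tag{6}
$$
Put $\kappa=0$ on $\mathbb R^n$ and $\kappa=n-1$ on $\mathbb S^n$. Bochner's formula, applied to the real components of $\Phi$, reads $\frac12\Delta e=|X|^2+\sum_a\operatorname{tr}(B_a\nabla_a\Delta\Phi)+\kappa e$. By (6),
$$
\tfrac12\Delta e=|X|^2-2\langle X,S\rangle-\sum_a\operatorname{tr}(B_a\nabla_aW)+\kappa e. \tag{7}
$$

**Lemma 4.** *If $n\le4$, then*
$$
\tfrac12\Delta e\ge\tfrac1n\operatorname{tr}W^2+\tfrac4n\operatorname{tr}(WT)-\sum_a\operatorname{tr}(B_a\nabla_aW)+\kappa e. \tag{8}
$$
*In particular, $e$ is subharmonic on any open set where $W=0$.*

*Proof.* By (4) and (5),
$$
|X|^2-2\langle X,S\rangle=|X-S|^2-|S|^2\ge\tfrac1n\operatorname{tr}(W+2T)^2-\operatorname{tr}T^2 .
$$
Expand the square, drop the term $(\frac4n-1)\operatorname{tr}T^2\ge0$, and insert the result in (7). ∎

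**Lemma 5.** *Suppose $W=0$ in the half-space $\{(x,t):x\in\mathbb R^2,\ t>0\}$. Define vector fields*
$$
Z_a=\tfrac12\partial_ae-\operatorname{tr}(B_aT),\qquad Y_a=tZ_a-\operatorname{tr}(B_tB_a).
$$
*Then $\operatorname{div}Y\ge0$.*

*Proof.* By (6), (7) and $\Delta\Phi=-T$,
$$
\operatorname{div}Z=|X|^2-4\langle X,S\rangle+\operatorname{tr}T^2=|X-2S|^2-4|S|^2+\operatorname{tr}T^2 .
$$
Inequality (5) with $n=3$ gives $|X-2S|^2\ge3\operatorname{tr}T^2$. Hence $\operatorname{div}Z\ge0$ by (4). Moreover,
$$
\sum_a\partial_a\operatorname{tr}(B_tB_a)=\tfrac12\partial_te-\operatorname{tr}(B_tT)=Z_t .
$$
Thus $\operatorname{div}Y=t\operatorname{div}Z\ge0$. ∎

The kinetic energy enters through one further inequality. Let $v$ be a smooth $q\times N$ matrix function and let $P=v^*v$. Since $A_a$ is Hermitian, $\partial_aP=(D_av)^*v+v^*D_av$. Expanding $|D_av-\beta vB_a|^2\ge0$ gives, for every real $\beta$,
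$$
\beta\operatorname{tr}(B_a\partial_aP)-\beta^2\operatorname{tr}(PB_a^2)\le|D_av|^2\qquad\text{a.e.} \tag{9}
$$
For the additional variable $t$ of a half-space, we set $D_t=\partial_t$.

## 3. The matrix equation and its flux

We consider three pairs of dimensions:
$$
(d,n)=(4,4),\quad(3,4),\quad(2,3).
$$
If $d=n$, let $\mathcal D=\mathbb R^4$. If $d=n-1$, let $\mathcal D=\mathbb R^d\times[0,\infty)$, with points $z=(x,t)$. In all cases, write $r=|z|$ for $z\in\mathcal D$.

**Proposition 6 (existence).** *Let $G\in C_c^\infty(\mathbb R^d;\mathcal H_N)$ be pointwise nonnegative, with $\int G$ positive definite. Then there are a constant $N\times N$ matrix $C$ and a function $\Phi\in C^\infty(\mathcal D;\mathcal H_N)$ with the following properties, where $Q=CGC^*$.*

*If $d=n$, then*
$$
-\Delta\Phi-(\nabla\Phi)^2=Q\quad\text{in }\mathcal D. \tag{10}
$$
*If $d=n-1$, then*
$$
-\Delta\Phi-(\nabla\Phi)^2=0\quad\text{in }\mathcal D,\qquad-\partial_t\Phi=Q\quad\text{on }\{t=0\}. \tag{11}
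$$
*In both cases, as $r\to\infty$,*
$$
\nabla^k\big(\Phi+(n-2)(\log r)I\big)=O(r^{-1-k}),\qquad k=1,2. \tag{12}
$$

We prove this in Section 5. First we derive the main theorem from it.

**Proposition 7 (flux inequalities).** *Let $\Phi$ and $Q$ be as in Proposition 6. Then*
$$
\int_{\mathbb R^4}\operatorname{tr}Q^2\ge\frac{32\pi^2}3N\qquad(d=4), \tag{13}
$$
$$
\int_{\mathbb R^3}\Big[\sum_{j=1}^3\operatorname{tr}\big(2B_j\partial_jQ-QB_j^2\big)-\operatorname{tr}Q^3\Big]_{t=0}\ge4\pi^2N\qquad(d=3), \tag{14}
$$
$$
\int_{\mathbb R^2}\operatorname{tr}Q^2\ge\pi N\qquad(d=2). \tag{15}
$$

*Proof.* By (12),
$$
B_a=-(n-2)\frac{z_a}{r^2}I+O(r^{-2}),\qquad\tfrac12\partial_re=-(n-2)^2Nr^{-3}+O(r^{-4}).
$$
Recall that $|\mathbb S^3|=2\pi^2$. For $n=4$, the outward flux of $\frac12\nabla e$ through a large sphere therefore tends to $-8\pi^2N$. Through a large hemisphere it tends to $-4\pi^2N$.

*Case $d=4$.* Since $Q$ has compact support, integration by parts and (10) give
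$$
\int\sum_a\operatorname{tr}\big(B_a\partial_aQ-QB_a^2\big)=\int\operatorname{tr}Q^2. \tag{16}
$$
Integrate (8), with $W=Q$, over a large ball and let the radius tend to infinity. We obtain
$$
-8\pi^2N\ge\tfrac14\int\operatorname{tr}Q^2-\int\operatorname{tr}Q^2,
$$
which is (13).

*Case $d=3$.* By Lemma 4, $e$ is subharmonic in $\mathcal D$. On the boundary, (11) gives
$$
B_t=-Q,\qquad X_{jt}=-\partial_jQ,\qquad X_{tt}=-\sum_{j=1}^3\big(\partial_jB_j+B_j^2\big)-Q^2 .
$$
Hence, at $t=0$,
$$
-\tfrac12\partial_te=\sum_{j=1}^3\operatorname{tr}\big(B_j\partial_jQ-Q\,\partial_jB_j-QB_j^2\big)-\operatorname{tr}Q^3 .
$$
This function has compact support. The divergence theorem on large half-balls shows that its integral over $\mathbb R^3$ is at least $4\pi^2N$. Integrating the term $Q\,\partial_jB_j$ by parts gives (14).

*Case $d=2$.* We use the field $Y$ of Lemma 5. On the boundary, its outward normal component is $-Y_t=\operatorname{tr}Q^2$. At infinity, the radial components satisfy
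$$
Z_r=-Nr^{-3}+Nr^{-3}+O(r^{-4}),\qquad Y_r=-Ntr^{-3}+O(r^{-3}).
$$
The integral of $t$ over the upper unit hemisphere in $\mathbb R^3$ is $\pi$. So the flux of $Y$ through a large hemisphere tends to $-\pi N$. Since $\operatorname{div}Y\ge0$, (15) follows. ∎

## 4. Proof of Theorem 1

We may assume that the integral on the right side is finite. Let $E$ be a subspace of finite dimension $N\ge1$ on which the relevant quadratic form is negative definite. We must bound $N$.

By monotone convergence and compactness of the unit sphere of $E$, the form stays negative definite when $V$ is replaced by $\min(V,m)$ with $m$ large. So we may assume that $V$ is bounded.

### Proof of (1) and (2)

By approximating a basis of $E$ in the form norm, we may assume $E\subset C_c^\infty(\mathbb R^d;\mathbb C^q)$. Let $U$ be the $q\times N$ matrix function whose columns are a basis of $E$. Apply Proposition 6 to $G=U^*U$, and put
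$$
v=UC^*,\qquad R=vv^* .
$$
Then $Q=v^*v$, so $\operatorname{tr}R^k=\operatorname{tr}Q^k$ for $k\ge1$. Every column of $v$ belongs to $E$. Summing over the columns gives
$$
\int\sum_j|D_jv|^2\le\int\operatorname{tr}(VR). \tag{17}
$$

*Let $d=3$.* Combine (14), inequality (9) with $\beta=\frac12$, and (17):
$$
4\pi^2N\le\int\Big(4\sum_j|D_jv|^2-\operatorname{tr}Q^3\Big)\le\int\big(4\operatorname{tr}(VR)-\operatorname{tr}R^3\big).
$$
Put $a=(\operatorname{tr}V^{3/2})^{2/3}$ and $b=(\operatorname{tr}R^3)^{1/3}$. By Hölder's inequality for traces, the last integrand is at most $4ab-b^3$. The maximum of this expression over $b\ge0$ is $\frac{16}{3\sqrt3}a^{3/2}$. Hence
$$
4\pi^2N\le\frac{16}{3\sqrt3}\int\operatorname{tr}V^{3/2},
$$
which proves (1).

*Let $d=4$.* By (16), inequality (9) with $\beta=1$, and (17),
$$
\int\operatorname{tr}Q^2\le\int\operatorname{tr}(VR)\le\Big(\int\operatorname{tr}V^2\Big)^{1/2}\Big(\int\operatorname{tr}Q^2\Big)^{1/2}. \tag{18}
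$$
Thus $\int\operatorname{tr}Q^2\le\int\operatorname{tr}V^2$, and (13) proves (2).

### Proof of (3)

Choose $\varepsilon>0$ such that $\|(H_A+\varepsilon)^{1/4}u\|^2<\int\langle u,Vu\rangle$ for all $u\in E\setminus\{0\}$. For $u\in E$, let $w(t)=\exp(-t\sqrt{H_A+\varepsilon})\,u$. The spectral theorem gives
$$
\int_0^\infty\big(\|w'\|^2+\|H_A^{1/2}w\|^2+\varepsilon\|w\|^2\big)\,dt=\|(H_A+\varepsilon)^{1/4}u\|^2 .
$$
Therefore the form
$$
\mathfrak a[w]=\int_{\mathcal D}\sum_a|D_aw|^2-\int_{\mathbb R^2}\langle w,Vw\rangle\big|_{t=0}
$$
is negative definite on an $N$-dimensional subspace of
$$
H^1(\mathbb R_+;L^2)\cap L^2\big(\mathbb R_+;\operatorname{dom}H_A^{1/2}\big).
$$
The form $\mathfrak a$ is continuous on this space. Finite sums of products $f(t)u(x)$, with $f\in C_c^\infty([0,\infty))$ and $u\in C_c^\infty(\mathbb R^2;\mathbb C^q)$, are dense in it. So $\mathfrak a$ is negative definite on an $N$-dimensional subspace of $C_c^\infty(\mathcal D;\mathbb C^q)$.

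Let the columns of $U$ be a basis of this subspace. Their boundary values are linearly independent, because $\mathfrak a[w]\ge0$ whenever $w|_{t=0}=0$. Apply Proposition 6 to $G=U^*U|_{t=0}$, and put
$$
v=UC^*,\qquad P=v^*v,\qquad R=vv^*|_{t=0}.
$$
Then $P|_{t=0}=Q$. Integration by parts using (11), followed by (9) with $\beta=1$, gives
$$
\int_{\mathbb R^2}\operatorname{tr}Q^2=\int_{\mathcal D}\sum_a\operatorname{tr}\big(B_a\partial_aP-PB_a^2\big)\le\int_{\mathcal D}\sum_a|D_av|^2\le\int_{\mathbb R^2}\operatorname{tr}(VR).
$$
As in (18), this implies $\int\operatorname{tr}Q^2\le\int\operatorname{tr}V^2$. Now (15) proves (3).

### Optimality

Let $q=1$ and $A=0$. For $d=3,4$, the function $u=(1+|x|^2)^{-(d-2)/2}$ solves $-\Delta u=V_0u$ with $V_0=d(d-2)(1+|x|^2)^{-2}$. One computes
$$
\int_{\mathbb R^3}V_0^{3/2}=\frac{3\sqrt3\,\pi^2}4,\qquad\int_{\mathbb R^4}V_0^2=\frac{32\pi^2}3 .
$$
For $d=2$, the function $u=(1+|x|^2)^{-1/2}$ has the harmonic extension $(|x|^2+(1+t)^2)^{-1/2}$. Hence $\sqrt{-\Delta}\,u=V_0u$ with $V_0=(1+|x|^2)^{-1}$, and $\int V_0^2=\pi$.

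In each case $u$ lies in the homogeneous energy space, in which $C_c^\infty$ is dense. So the potential $\lambda V_0$ produces a negative eigenvalue for every $\lambda>1$. Letting $\lambda\downarrow1$ shows that none of the three constants can be lowered. ∎

## 5. Proof of Proposition 6

Let $n\in\{3,4\}$, and put
$$
c=\frac{n(n-2)}4,\qquad\Omega(z)=\frac2{1+|z|^2},\qquad\psi=\frac{n-2}2\log\Omega .
$$
By stereographic projection, $\mathcal D\cup\{\infty\}$ with the metric $g=\Omega^2dz^2$ is a compact manifold $M$. It is the unit sphere if $d=n$, and a closed hemisphere if $d=n-1$. Let $\nu$ be the outward unit normal of $\partial M$. When $M$ is the sphere, all boundary terms below are omitted.

For a matrix function $\Theta$ we have
$$
\Delta\Theta+(\nabla\Theta)^2+2\nabla\psi\cdot\nabla\Theta=\Omega^2\big(\Delta_g\Theta+(\nabla_g\Theta)^2\big),\qquad-\partial_t\Theta|_{t=0}=\Omega\,\partial_\nu\Theta. \tag{19}
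$$
Also,
$$
\Delta\psi+|\nabla\psi|^2=-c\,\Omega^2,\qquad\partial_t\psi|_{t=0}=0. \tag{20}
$$

We use the standard local and global $W^{2,p}$ and Schauder estimates for the scalar Laplacian with Neumann data [ADN], applied entry by entry. In particular, if $\int_M\Psi=0$ and $p>n$, then
$$
\|\Psi\|_{C^{1,1-n/p}}\le K_p\big(\|\Delta_g\Psi\|_{L^p}+\|\partial_\nu\Psi\|_{C^1(\partial M)}\big). \tag{21}
$$

### 5.1. Two Liouville theorems

**Lemma 8.** *The following hold for every matrix size $N\ge1$.*

*(a) Every smooth $\mathcal H_N$-valued solution of $\Delta\Theta+(\nabla\Theta)^2=0$ on $\mathbb R^n$ is constant.*

*(b) For $0\le s\le1$, there is no smooth $\mathcal H_N$-valued solution of*
$$
\Delta_g\Psi+s(\nabla_g\Psi)^2=cI\ \text{ in }M,\qquad\partial_\nu\Psi=0\ \text{ on }\partial M .
$$

*Proof.* (a) Let $e=|\nabla\Theta|^2$. Taking the trace of the equation gives $e=-\Delta\operatorname{tr}\Theta$. For a real cutoff function $\eta$,
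$$
\int\eta^2e=2\int\eta\,\nabla\eta\cdot\nabla\operatorname{tr}\Theta\le2\sqrt N\Big(\int\eta^2e\Big)^{1/2}\|\nabla\eta\|_{L^2}.
$$
So $\int\eta^2e\le4N\int|\nabla\eta|^2$. The average of $e$ over a ball of radius $\rho$ is therefore $O(\rho^{-2})$. By Lemma 4, $e$ is subharmonic, and the mean value inequality gives $e=0$.

(b) For $s=0$, integrating the equation gives a contradiction. Let $s>0$. If $M$ is a hemisphere, even reflection gives a $C^2$ solution on $\mathbb S^n$, which is smooth by elliptic regularity. So we may assume $M=\mathbb S^n$.

Apply Lemma 4 to $\Phi=s\Psi$, for which $W=-scI$. Since $4sc/n\le n-2$,
$$
\tfrac12\Delta_ge\ge\frac{N(sc)^2}n+\Big(n-1-\frac{4sc}n\Big)e>0 .
$$
This is impossible on a closed manifold. ∎

### 5.2. A gradient bound

**Lemma 9.** *For every $N$ and $b>0$ there is $K<\infty$ with the following property. If $\Theta\in C^\infty(M;\mathcal H_N)$ satisfies*
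$$
\|\Delta_g\Theta+(\nabla_g\Theta)^2\|_{L^\infty}+\|\partial_\nu\Theta\|_{C^1(\partial M)}\le b,
$$
*then $\|\nabla_g\Theta\|_{L^\infty}\le K$.*

*Proof.* Suppose not. Then there are such functions $\Theta_k$ with $m_k=\max|\nabla_g\Theta_k|\to\infty$. After a rotation preserving $M$, the maximum is attained at a point $z_k\in\mathcal D$ with $|z_k|\le1$. Define
$$
\Xi_k(y)=\Theta_k(z_k+y/m_k)-\Theta_k(z_k),\qquad y\in m_k(\mathcal D-z_k).
$$
Since $\Omega\le2$ and $\Omega(z_k)\ge1$, the Euclidean gradients satisfy $|\nabla\Xi_k|\le2$ and $|\nabla\Xi_k(0)|\ge1$.

By (19), $\Delta\Xi_k+(\nabla\Xi_k)^2\to0$ uniformly. If there is a boundary, it is a hyperplane, and the Neumann data of $\Xi_k$ tend to zero in $C^1$. Local $W^{2,p}$ estimates with $p>n$ therefore bound $\Xi_k$ in $C^{1,1-n/p}$ on bounded sets, up to the boundary.

Pass to a subsequence along which the distance from $0$ to the boundary either tends to infinity or converges. In the second case, make bounded translations so that the half-space is fixed. A further subsequence converges in $C^1_{\rm loc}$, up to the boundary, to a nonconstant Lipschitz function $\Xi$. It solves $\Delta\Xi+(\nabla\Xi)^2=0$ weakly, either on $\mathbb R^n$ or on a half-space with zero Neumann data. In the latter case, even reflection gives a Lipschitz weak solution on $\mathbb R^n$.

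Since $\Delta\Xi$ is bounded, $\Xi$ is locally $C^{1,\alpha}$, and then smooth by Schauder theory. This contradicts Lemma 8(a). ∎

### 5.3. Continuation modulo a finite group

The next lemma is a form of the degree modulo two. We include its proof.

**Lemma 10.** *Let a finite group $\Gamma$ act by bounded linear maps on real Banach spaces $\mathcal X$ and $\mathcal Y$. Let $F:[0,1]\times\mathcal X\to\mathcal Y$ be smooth and equivariant, with $D_xF$ everywhere Fredholm of index zero. Assume that:*

1. *the set $\mathcal Z=F^{-1}(0)$ is compact;*
2. *$\Gamma$ acts freely on $\mathcal Z$;*
3. *the zeros of $F(0,\cdot)$ form exactly one orbit, and $D_xF$ is invertible there.*

*Then $F(1,\cdot)$ has a zero.*

*Proof.* Suppose it has none.

Let $x_0\in\mathcal X$ have trivial stabilizer, and let $y\in\mathcal Y$. Choose a product $f$ of continuous affine functions with $f(x_0)=1$ and $f(\sigma x_0)=0$ for all $\sigma\in\Gamma\setminus\{1\}$. Then
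$$
p(x)=\sum_{\sigma\in\Gamma}f(\sigma^{-1}x)\,\sigma y
$$
is smooth and equivariant, and $p(x_0)=y$.

The cokernels of $D_xF$ are finite-dimensional, surjectivity is an open condition, and $\mathcal Z$ is compact. So there are finitely many such maps $p_1,\dots,p_m$ for which
$$
\widetilde F(s,x,a)=F(s,x)+s\sum_{i=1}^ma_ip_i(x),\qquad a\in\mathbb R^m,
$$
has surjective derivative in $(x,a)$ at every point of $\mathcal Z\times\{0\}$. At the points with $s=0$, surjectivity holds by assumption 3.

By the implicit function theorem, the zeros of $\widetilde F$ in a small invariant neighbourhood of $\mathcal Z\times\{0\}$ form a smooth manifold $\mathcal M$ of dimension $m+1$. We take the neighbourhood so small that it avoids $s=1$ and $\Gamma$ acts freely on it. The boundary of $\mathcal M$ is its part in $\{s=0\}$. On this boundary, the projection to $a$ is a local diffeomorphism.

Since $\mathcal M$ is locally compact, $\mathcal Z\times\{0\}$ has an invariant open neighbourhood $\mathcal N\subset\mathcal M$ with compact closure in $\mathcal M$. The compact set $\overline{\mathcal N}\setminus\mathcal N$ contains no point with $a=0$, and hence none with $|a|$ small.

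By Sard's theorem, choose a small regular value $a$ of the projection $\mathcal N\to\mathbb R^m$. Its fibre is a compact one-dimensional manifold with a free action of $\Gamma$. Since the perturbation vanishes at $s=0$, the boundary of the fibre is exactly one orbit. The quotient by $\Gamma$ is then a compact one-dimensional manifold with exactly one boundary point, which is impossible. ∎

### 5.4. Construction of the solution

If $d=n$, put $G_0=\Omega^{-2}G$. If $d=n-1$, put $G_0=0$ and $G_1=\Omega^{-1}G$. These functions are smooth on $M$ and $\partial M$ respectively, because $G$ has compact support.

The matrix $\int_MG_0+\int_{\partial M}G_1$ is positive definite. Replacing $G$ by $C_0GC_0^*$ for a suitable invertible $C_0$, we may assume that
$$
\int_MG_0+\int_{\partial M}G_1=c|M|\,I. \tag{22}
$$

Let $\mathcal T_N$ be the space of complex lower triangular $N\times N$ matrices with real diagonal. Like $\mathcal H_N$, it has real dimension $N^2$. Fix $0<\alpha<1$, and set
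$$
\mathcal X=\Big\{\Psi\in C^{2,\alpha}(M;\mathcal H_N):\int_M\Psi=0\Big\}\times\mathcal T_N,
$$
$$
\mathcal Y=C^{0,\alpha}(M;\mathcal H_N)\times C^{1,\alpha}(\partial M;\mathcal H_N).
$$
Define the smooth map
$$
F(s,\Psi,C)=\Big(-\Delta_g\Psi-s(\nabla_g\Psi)^2+cI-CG_0C^*,\ \ \partial_\nu\Psi-CG_1C^*\Big).
$$
Let $\Gamma$ be the group of diagonal matrices $\sigma$ with diagonal entries $\pm1$. It acts on $\mathcal X$ by $(\Psi,C)\mapsto(\sigma\Psi\sigma,\sigma C)$, and on $\mathcal Y$ by conjugation. The map $F$ is equivariant.

At any zero of $F$, the function $\Psi$ is smooth by elliptic regularity. Integrating the two components of $F$, adding, and using (22), we find that every zero satisfies
$$
CC^*+\frac s{c|M|}\int_M(\nabla_g\Psi)^2=I. \tag{23}
$$
We now check the hypotheses of Lemma 10.

**Index.** On functions of mean zero, the map $\Psi\mapsto(-\Delta_g\Psi,\partial_\nu\Psi)$ is injective. Its range is $\{(f,h):\int_Mf+\int_{\partial M}h=0\}$, which has codimension $N^2$. Adding the factor $\mathcal T_N$ to the domain makes the index zero. The remaining terms in the derivative of $F$ are compact operators.

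**Compactness.** In this paragraph, all constants are uniform over the zeros of $F$. By (23), both $C$ and $s\int_M|\nabla_g\Psi|^2$ are bounded. The function $\Theta=s\Psi$ satisfies
$$
\Delta_g\Theta+(\nabla_g\Theta)^2=s(cI-CG_0C^*),\qquad\partial_\nu\Theta=sCG_1C^* .
$$
So Lemma 9 gives $s\|\nabla_g\Psi\|_\infty\le K$.

Thus $f=s(\nabla_g\Psi)^2$ is bounded in $L^1$ and satisfies $\|f\|_\infty\le K\|\nabla_g\Psi\|_\infty$. Fix $p>n$. Since $\|f\|_p\le\|f\|_1^{1/p}\|f\|_\infty^{1-1/p}$, estimate (21) gives
$$
\|\Psi\|_{C^{1,1-n/p}}\le K'\big(1+\|\nabla_g\Psi\|_\infty^{1-1/p}\big).
$$
The exponent on the right is less than one, so $\Psi$ is bounded in $C^{1,1-n/p}$. Schauder estimates then bound it in every $C^k$. Hence the zero set is compact in $[0,1]\times\mathcal X$.

**Freeness.** Suppose that $\sigma\ne I$ fixes a zero $(s,\Psi,C)$, and let $J=\{j:\sigma_{jj}=-1\}$. Since $\sigma C=C$, the rows of $C$ with index in $J$ vanish. Since $\sigma\Psi\sigma=\Psi$, the function $\Psi$ is block diagonal with respect to $J$ and its complement. Its $J\times J$ block therefore satisfies
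$$
\Delta_g\Psi_J+s(\nabla_g\Psi_J)^2=cI,\qquad\partial_\nu\Psi_J=0 .
$$
This contradicts Lemma 8(b).

**The zeros at $s=0$.** By (23), $C$ is unitary. A unitary triangular matrix with real diagonal belongs to $\Gamma$. Conversely, for each $C\in\Gamma$, the linear equation for $\Psi$ has exactly one solution of mean zero, by (22). So the zeros form one orbit.

Let $(\dot\Psi,\dot C)$ lie in the kernel of the derivative at the zero with $C=I$. Integrating the linearized equations gives $\dot C+\dot C^*=0$. Since $\dot C\in\mathcal T_N$, it follows that $\dot C=0$, and then $\dot\Psi=0$. The derivative is injective and has index zero, so it is invertible. By equivariance, the same holds on the whole orbit.

**Conclusion.** Lemma 10 gives a zero $(\Psi,C)$ of $F(1,\cdot)$. On $\mathcal D$, put
$$
\Phi=\Psi+\psi I .
$$
By (19) and (20),
$$
-\Delta\Phi-(\nabla\Phi)^2=\Omega^2\,CG_0C^*,\qquad-\partial_t\Phi|_{t=0}=\Omega\,CG_1C^* .
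$$
These are the equations (10) and (11).

Finally, $\Psi$ and $\psi+(n-2)\log r$ are smooth functions of $z/|z|^2$ near $z=\infty$, up to the boundary. The chain rule gives (12). This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** We use the lifting argument of Laptev and Weidl [LW], which was applied to the CLR bound in [Hu]. We also use their theorem that, for $\gamma\ge\frac32$ and every $m\ge1$,
$$
\operatorname{Tr}(-\Delta-V)_-^\gamma\le L^{\rm cl}_{\gamma,m}\int_{\mathbb R^m}V_+^{\gamma+m/2}. \tag{24}
$$

Let $d\ge5$, and write points of $\mathbb R^d$ as $(x,y)\in\mathbb R^4\times\mathbb R^{d-4}$. As before, we may assume that $V\ge0$ is bounded. Suppose the form of $-\Delta-V$ is negative definite on a space of dimension $N$. By density, we may take this space inside $C_c^\infty(\mathbb R^4)\otimes\mathcal F$, where $\mathcal F\subset C_c^\infty(\mathbb R^{d-4})$ is finite-dimensional.

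Give $\mathcal F$ the $L^2$ inner product. Define a Hermitian operator $\mathcal V(x)$ on $\mathcal F$ by
$$
\langle f,\mathcal V(x)f\rangle=\int\big(V(x,y)|f|^2-|\nabla f|^2\big)\,dy .
$$
Then $N\le N_-(-\Delta_x-\mathcal V_+)$. By the min–max principle and (24),
$$
\operatorname{tr}\mathcal V(x)_+^2\le\operatorname{Tr}\big(-\Delta_y-V(x,\cdot)\big)_-^2\le L^{\rm cl}_{2,d-4}\int V(x,y)^{d/2}\,dy .
$$
The constant in (2) equals $3L^{\rm cl}_{0,4}$, and $L^{\rm cl}_{0,4}L^{\rm cl}_{2,d-4}=L^{\rm cl}_{0,d}$. So (2) gives $N\le3L^{\rm cl}_{0,d}\int V^{d/2}$. ∎

**Proof of Corollary 3.** In stereographic coordinates, write $h=w^2dx^2$. Let $f$ be a smooth function vanishing near the pole, and put $u=w^{(d-2)/2}f$. Conformal covariance gives
$$
\int_{\mathbb S^d}\big(\bar fP_hf-\lambda|f|^2\big)\,dv_h=\int_{\mathbb R^d}\big(|\nabla u|^2-\lambda w^2|u|^2\big)\,dx .
$$
Such functions $f$ are dense in $H^1(\mathbb S^d)$. For $\lambda>\lambda_k(h)$, Theorem 1 therefore yields
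$$
k\le N_-(-\Delta-\lambda w^2)\le S_d^{-d/2}\lambda^{d/2}\operatorname{Vol}(h).
$$
Hence $\Lambda_k\ge k^{2/d}S_d$. The reverse inequality follows from $\Lambda_1=S_d$ and the subadditivity $\Lambda_{k+l}^{d/2}\le\Lambda_k^{d/2}+\Lambda_l^{d/2}$ on the sphere [HPP, (1.6) and (3.17)]. ∎

## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I*, Comm. Pure Appl. Math. 12 (1959), 623–727.

[AH] B. Ammann, E. Humbert, *The second Yamabe invariant*, J. Funct. Anal. 235 (2006), 377–412.

[BL] R. Benguria, M. Loss, *A simple proof of a theorem of Laptev and Weidl*, Math. Res. Lett. 7 (2000), 195–203.

[Co] T. Carvalho Corso, *A generalized three lines lemma in Hardy-like spaces*, arXiv:2407.10117.

[CR] T. Carvalho Corso, T. Ried, *On a variational problem related to the Cwikel–Lieb–Rozenblum and Lieb–Thirring inequalities*, arXiv:2403.04347.

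[Cw] M. Cwikel, *Weak type estimates for singular values and the number of bound states of Schrödinger operators*, Ann. of Math. 106 (1977), 93–100.

[FGL] R. L. Frank, D. Gontier, M. Lewin, *Optimizers for the finite-rank Lieb–Thirring inequality*, arXiv:2109.05984.

[Fr] R. L. Frank, *The Lieb–Thirring inequalities: recent results and open problems*, arXiv:2007.09326.

[GGM] V. Glaser, H. Grosse, A. Martin, *Bounds on the number of eigenvalues of the Schrödinger operator*, Comm. Math. Phys. 59 (1978), 197–212.

[GMGT] V. Glaser, A. Martin, H. Grosse, W. Thirring, *A family of optimal conditions for the absence of bound states in a potential*, in Studies in Mathematical Physics, Princeton Univ. Press, 1976, 169–194.

[HKRV] D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter, *Cwikel's bound reloaded*, Invent. Math. 231 (2023), 111–167.

[HPP] E. Humbert, R. Petrides, B. Premoselli, *A Weyl law for conformal eigenvalues and Cwikel–Lieb–Rozenblum inequalities on manifolds*, arXiv:2612.12858.

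[Hu] D. Hundertmark, *On the number of bound states for Schrödinger operators with operator-valued potentials*, Ark. Mat. 40 (2002), 73–87.

[Li] E. H. Lieb, *Bounds on the eigenvalues of the Laplace and Schroedinger operators*, Bull. Amer. Math. Soc. 82 (1976), 751–753; *The number of bound states of one-body Schroedinger operators and the Weyl problem*, Proc. Sympos. Pure Math. 36 (1980), 241–252.

[LT] E. H. Lieb, W. Thirring, *Inequalities for the moments of the eigenvalues of the Schrödinger Hamiltonian and their relation to Sobolev inequalities*, in Studies in Mathematical Physics, Princeton Univ. Press, 1976, 269–303.

[LW] A. Laptev, T. Weidl, *Sharp Lieb–Thirring inequalities in high dimensions*, Acta Math. 184 (2000), 87–111.

[OA] OpenAI, *Sharp one-dimensional Lieb–Thirring constants* (23 September 2026) and *Sharp one-dimensional Lieb–Thirring inequalities for matrix potentials* (5 October 2026), preprints, github.com/openai/math.

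[Ro] G. V. Rozenblum, *Distribution of the discrete spectrum of singular differential operators*, Dokl. Akad. Nauk SSSR 202 (1972), 1012–1015.

[RS] L. Read, M. R. Schulz, *The sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues*, arXiv:2609.10478.

[RSS] R. Reuvers, J. P. Solovej, D. Stuart, *Stability of matter interacting with classical non-abelian gauge fields*, arXiv:2610.08313.

[VW] S. Vugalter, T. Weidl, *On the discrete spectrum of a pseudo-relativistic two-body pair operator*, arXiv:math-ph/0111044.
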